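\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{df}{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\HH}{\mathcal{H}}

\begin{document}

\title{Convergent Pad\'e Approximation to Arbitrary Analytic Germs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a local, almost everywhere form of the Pad\'e conjecture. For every function holomorphic at the origin, a subsequence of the diagonal Pad\'e approximants converges in measure on some disk about the origin, and pointwise on that disk off a set of Hausdorff dimension zero. We also prove convergence without exceptional sets. If the function is meromorphic in the unit disk, then along a subsequence the better of two consecutive approximants converges uniformly on any disk $|z|\le\rho<1/200$, away from the poles. For entire functions, and more generally for functions whose singular set has zero capacity, some subsequence converges at any given point of holomorphy. The disk result extends to multipoint approximants, and the theorems apply to Cauchy transforms of arbitrary compactly supported complex measures.
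\end{abstract}

\maketitle

\section{Introduction}

Diagonal Pad\'e approximants are the rational functions of type $(n,n)$ that match a power series to the highest order that a count of parameters allows. They are the convergents of its continued fraction and a standard tool for summing series and continuing functions analytically. The monograph \cite{BGM} and the survey \cite{ABMS} describe the theory and its uses.

The main convergence theorems all use global information about the function. Markov's theorem \cite{Mar} requires the Cauchy transform of a positive measure on a segment. Nuttall \cite{Nut} and Pommerenke \cite{Pom} obtain convergence in measure and in capacity when the function is single-valued off a set of zero capacity, and Stahl \cite{St1} allows branching around such a set. For Cauchy integrals of complex densities, Gonchar and Rakhmanov \cite{GR} need the contour to be symmetric in the field created by the interpolation points. Baratchart and Yattselev \cite{BY} showed that on an analytic arc this symmetry can be achieved by a suitable choice of the points. They deduced locally uniform convergence for Dini-continuous non-vanishing densities. The present paper asks what remains true when neither the contour nor the density is subject to any condition, that is, for an arbitrary analytic germ.

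The full sequence cannot be expected to converge. It may be unbounded at every point other than the origin, even for an entire function \cite{Wal}. For a function holomorphic in a disk it need not converge in measure near the origin \cite{Lub83,Rak}. Baker, Gammel and Wills \cite{BGW} conjectured in 1961 that a \emph{subsequence} converges locally uniformly in the disk of meromorphy, away from the poles. This Pad\'e conjecture was disproved by Lubinsky \cite{Lub03}, and Buslaev \cite{Bus} gave a holomorphic counterexample. Weaker forms were proposed by Stahl \cite{St2}, with convergence in capacity, and by Baker \cite{Bak}, who allowed several subsequences to be patched together; see \cite{Lub14}. In \cite[Sec.~1]{Lub03} Lubinsky also raised the possibility of an example in which no subsequence converges, even pointwise, in any neighborhood of the origin.

Few positive results cover all germs. The closest one is due to Lubinsky \cite{Lub95}: along a subsequence, the origin attracts a zero proportion of the poles. This gives a property resembling convergence in capacity, but not convergence in measure on a fixed disk. Convergence of a subsequence at each point of the resolvent set is known when the continued fraction corresponds to a bounded tridiagonal operator \cite{AKV}, and pairs of consecutive approximants have been studied in that setting \cite{Beck,Bak}. Analyticity of the function does not imply this boundedness.

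We show that every germ has a subsequence of diagonal approximants converging in measure on a disk about the origin (Theorem \ref{thm:measure}). A further subsequence converges at all points of that disk outside a set of dimension zero. Thus an example of the pointwise kind envisaged by Lubinsky can fail to converge near the origin only on a very thin set. We also show that there is no exceptional set at all if the subsequence may depend on the point, and that the radius can then be taken to be a universal fraction of the radius of meromorphy (Theorem \ref{thm:pair} and Corollary \ref{cor:point}). In the setting of the Nuttall--Pommerenke theorem the same conclusion holds at every point of holomorphy (Theorem \ref{thm:polar}).

The proofs use no asymptotics of orthogonal polynomials. The errors of two consecutive approximants combine into a function without poles, to which the maximum principle applies. We find an index at which this function is small by repeatedly halving the range of indices. Each halving costs a factor that is exponential only in the length of the current range, so the total cost is exponential in $n$ with an absolute base. The procedure is modeled on the bisection argument by which a geodesic in a hyperbolic space is shown to stay near any path joining its ends \cite{Gro}. To pass from a pair to a single subsequence we examine the approximants that follow the selected pair. Either many of them are far apart, and then their exceptional sets are almost disjoint, or one of them nearly reappears much later, and then it has extra contact with the function at the origin.

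Section \ref{sec:main} states the results. Section \ref{sec:aux} collects polynomial estimates and proves the bisection lemma. The theorems are proved in Section \ref{sec:proofs}, and Section \ref{sec:ex} gives examples showing the role of the various features of the statements.

\section{Main Results}\label{sec:main}

Let $a_0,a_1,\dots$ be points, not necessarily distinct, at which a function $f$ is holomorphic. We call them nodes and put $v_n(z):=\prod_{\nu=0}^{2n}(z-a_\nu)$.

\begin{df}[Diagonal Pad\'e Approximant]
The $n$-th diagonal approximant to $f$ is $\Pi_n=p_n/q_n$, where $p_n$ and $q_n\not\equiv0$ are polynomials of degree at most $n$ such that the linearized error
\[
r_n:=q_nf-p_n
\]
vanishes at the zeros of $v_n$, counting multiplicities. The approximants are called classical if all nodes equal $0$, and multipoint in general.
\end{df}

Such a pair $(p_n,q_n)$ always exists, and the rational function $\Pi_n$ does not depend on its choice. We make no normality assumption. We write $e_n:=f-\Pi_n$, where $\Pi_n$ is taken in lowest terms, and we set $e_{-1}:=\infty$.

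\subsection{Convergence in Measure}

We denote logarithmic capacity by $\cp$. For $\alpha>0$, the Hausdorff content $\HH^\alpha(E)$ is the infimum of $\sum\varrho_j^\alpha$ over all coverings of $E$ by disks of radii $\varrho_j$.

\begin{thm}\label{thm:measure}
There is an absolute constant $C$ with the following property. For every $f$ holomorphic in the unit disk there exist $\rho\in(0,1/(2C)]$, an infinite set $\mathcal S\subset\N$, and sets $E_k$, $k\in\mathcal S$, such that the classical approximants satisfy
\begin{equation}\label{eq:measure}
|f(z)-\Pi_k(z)|\le|Cz|^{2k+1},\qquad |z|\le\rho,\quad z\notin E_k,
\end{equation}
and $\HH^\alpha(E_k)\to0$ along $\mathcal S$ for every $\alpha>0$. Moreover, either $\rho=1/(2C)$ or $\cp(E_k)\to0$.

The set $\mathcal S$ can be chosen so that $\Pi_k\to f$ at every point of $\{|z|\le\rho\}$ outside a set of Hausdorff dimension zero, and uniformly on the circle $|z|=t$ for every $t\le\rho$ outside a set of radii of Hausdorff dimension zero.
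\end{thm}

After a dilation the theorem applies to any function holomorphic at the origin. The case $\alpha=2$ gives convergence in planar measure at a geometric rate.

The radius $\rho$ may depend on $f$, and convergence in capacity is obtained in only one of the two alternatives. We do not prove that either restriction is necessary.

\subsection{Convergence at Every Point}

Throughout this subsection $\kappa:=200$ for classical approximants, and $\kappa:=600$ for multipoint approximants whose nodes all lie in $\{|z|\le\rho\}$.

\begin{thm}\label{thm:pair}
Let $f$ be holomorphic with $|f|\le1$ in the unit disk, and let $0<\rho\le1/\kappa$. For every $n\ge1$ there is $m\in\{0,\dots,n\}$ such that
\begin{equation}\label{eq:pair}
\min\{|e_{m-1}(z)|,|e_m(z)|\}\le n^2(\kappa\rho)^n\qquad\text{for all }|z|\le\rho.
\end{equation}
\end{thm}

The index $m$ does not depend on $z$. The proof computes it from $\rho$ and the polynomials $p_k,q_k$, $k\le n$. Which of the two approximants is the better one does depend on $z$. We have not tried to optimize $\kappa$, but the exponent $n$ is sharp; see Section \ref{sec:ex}.

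\begin{cor}\label{cor:point}
Let $f$ be meromorphic in the unit disk and holomorphic at the nodes, and let $0<\rho<1/\kappa$. Along some sequence of indices $m\to\infty$, the quantity $\min\{|e_{m-1}|,|e_m|\}$ tends to zero uniformly on compact subsets of $\{|z|\le\rho\}$ that contain no pole of $f$. At every point of this disk other than a pole,
\[
\liminf_{n\to\infty}|f(z)-\Pi_n(z)|^{1/n}\le\kappa\rho<1.
\]
\end{cor}

For instance, let $\sum c_j$ be a series with $\limsup|c_j|^{1/j}<1/200$. Its diagonal Shanks transforms are the values $\Pi_n(1)$ for $f=\sum c_jz^j$. By the corollary, the sum of the series is always a limit point of these transforms.

\subsection{Singular Sets of Zero Capacity}

The next theorem covers all entire functions and all functions meromorphic in the plane and holomorphic at $0$.

\begin{thm}\label{thm:polar}
Let $E\subset\C\setminus\{0\}$ be a closed subset of $\C$ of zero capacity, and let $f$ be holomorphic and single-valued in $\C\setminus E$. There are indices $m=m(n)\le n$ such that the classical approximants satisfy
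\[
\min\{|e_{m-1}|,|e_m|\}^{1/n}\to0\quad\text{locally uniformly in }\C\setminus E.
\]
In particular, $\liminf_{n\to\infty}|f(z)-\Pi_n(z)|^{1/n}=0$ for every $z\in\C\setminus E$.
\end{thm}

By Wallin's example \cite{Wal}, the corresponding upper limit of $|f(z)-\Pi_n(z)|$ can be infinite at every $z\ne0$.

\subsection{Cauchy Integrals}

Let $f_\mu(z):=\int(z-t)^{-1}d\mu(t)$. Diagonal approximants commute with the substitution $z\mapsto1/z$. Applying Theorem \ref{thm:measure} and Corollary \ref{cor:point} to $f_\mu(1/z)$ therefore gives the following.

\begin{cor}\label{cor:cauchy}
Let $\mu$ be any complex Borel measure supported in the closed unit disk.
\begin{itemize}
\item[(a)] A subsequence of the diagonal Pad\'e approximants at infinity converges to $f_\mu$ in a neighborhood of infinity, outside a set of Hausdorff dimension zero.
\item[(b)] At each point with $|z|>200$, some subsequence of these approximants converges geometrically to $f_\mu(z)$.
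\item[(c)] If $R>600$, then for any sequence of nodes in $\{R\le|z|\le\infty\}$ and at each point of this set, some subsequence of the multipoint approximants converges geometrically to $f_\mu$.
\end{itemize}
\end{cor}

The conclusions are weaker than the strong asymptotics of \cite{BY}, but they require nothing of the support or the density of $\mu$.

\section{Auxiliary Material}\label{sec:aux}

Sections \ref{sub:poly} and \ref{sub:exc} contain estimates of a classical kind. Section \ref{sub:cross} sets up the algebra of the approximants, and Section \ref{sub:bis} contains the lemma on which all the proofs rest.

\subsection{Polynomial Inequalities}\label{sub:poly}

We write $\|\cdot\|$ for the supremum norm on the unit circle. The Mahler measure of $B=c\prod(z-b)$ is $M(B):=|c|\prod\max(1,|b|)$. It is multiplicative. If $\deg B\le d$, then
\begin{equation}\label{eq:basic}
2^{-d}\|B\|\le M(B)\le\|B\|,\qquad |B(z)|\le\|B\|\max(1,|z|)^d.
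\end{equation}
Applied to $B(tz)$, the last inequality gives $\max_{|z|=t}|B|\ge t^d\|B\|$ for $0<t\le1$.

If $B\not\equiv0$ and $F$ is holomorphic on the closed unit disk, then
\begin{equation}\label{eq:div}
|F(z)|\le\frac{\|BF\|}{M(B)(1-|z|)^d},\qquad |z|<1.
\end{equation}
To see this, replace each factor $z-b$ of $B$ with $|b|<1$ by $1-\bar bz$. The resulting polynomial $B^*$ has the same modulus as $B$ on the circle and satisfies $|B^*(z)|\ge M(B)(1-|z|)^d$ in the disk. Now apply the maximum principle to $B^*F$.

\subsection{Exceptional Sets}\label{sub:exc}

If $B_0$ is monic of degree $d_0\ge1$, the set $\{|B_0|\le\eta^{d_0}\}$ has capacity $\eta$ and area at most $\pi\eta^2$ \cite[Ch.~5]{Ran}. By Cartan's lemma its $\alpha$-content is at most $C_\alpha\eta^\alpha$ \cite[Ch.~6]{BGM}.

\begin{lem}\label{lem:min}
Let $\deg B\le d$ and $0<\eta<1$. Then $|B(z)|\ge(\eta/4)^d\|B\|$ for $|z|\le1$, outside a set of capacity at most $\eta$, area at most $\pi\eta^2$, and $\alpha$-content at most $C_\alpha\eta^\alpha$.
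\end{lem}

\begin{proof}
Assume $B\not\equiv0$, and let $B_0$ be the monic polynomial formed by the zeros of $B$ in $\{|z|<2\}$. For $|z|\le1$ and $|b|\ge2$ we have $|z-b|\ge|b|/2$. For $|b|<2$ we have $\max(1,|b|)<2$. Hence $|B(z)|\ge2^{-d}M(B)|B_0(z)|\ge4^{-d}\|B\||B_0(z)|$. The set $\{|B_0|<\eta^d\}$ is empty if $B_0=1$, and otherwise lies in $\{|B_0|\le\eta^{\deg B_0}\}$.
\end{proof}

The next lemma turns a bound on area into a bound on content.

\begin{lem}\label{lem:content}
Let $0<\alpha<1$, $0<\delta\le1/2$, $\tau>0$, and $\deg q\le d$. Suppose that $\{|z|\le1:|q(z)|<\tau\}$ has area less than $\pi\delta^2$. Then
\[
|q(z)|\ge\tau\exp\Big(-\frac{\pi d\,\delta^{\alpha/2}}{\sin\pi\alpha}\Big)
\]
for $|z|\le1/2$, outside a set of $\alpha$-content at most $5\delta^{\alpha/2}$.
\end{lem}

\begin{proof}
Put $\eta=\delta^{\alpha/2}$, and let $N(z,s)$ be the number of zeros of $q$ within distance $s$ of $z$. Let $Z$ be the set of $z$ such that $N(z,s)>ds^\alpha/\eta$ for some $s>0$. The radii of any disjoint family of such disks satisfy $\sum s^\alpha\le\eta$. Vitali's covering lemma therefore gives $\HH^\alpha(Z)\le5\eta$.

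Let $z\notin Z$ and $|z|\le1/2$. There is a point $w$ with $|w-z|\le\delta$ and $|q(w)|\ge\tau$. Summing over the zeros $b$ of $q$, we get
\[
\log\frac{|q(w)|}{|q(z)|}\le\sum_b\log\Big(1+\frac{\delta}{|z-b|}\Big)
=\int_0^\infty\frac{\delta N(z,s)}{s(s+\delta)}\,ds
\le\frac{d\,\delta^\alpha}{\eta}\,\frac{\pi}{\sin\pi\alpha}.\qedhere
\]
\end{proof}

\subsection{Cross Products}\label{sub:cross}

For each $k\ge0$ fix a pair $y_k=(q_k,p_k)$ as in the definition. To \emph{scale} $y_k$ means to multiply it by a non-zero constant, which does not change $\Pi_k$. We add the vector $y_{-1}=(0,-1)$, which may also be scaled. Thus $q_{-1}=0$ and $r_{-1}=-p_{-1}$ is a non-zero constant. We put $v_{-1}=1$.

For $-1\le j<k$ let
\[
W_{jk}:=q_jp_k-q_kp_j=q_kr_j-q_jr_k.
\]
The first expression shows that $W_{jk}$ is a polynomial, of degree at most $j+k$ if $j\ge0$. The second shows that it is divisible by $v_j$. Also $W_{-1,k}=r_{-1}q_k$. In all cases,
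\begin{equation}\label{eq:B}
W_{jk}=v_jB_{jk},\qquad \deg B_{jk}\le k-j-1.
\end{equation}
Any three vectors in $\C^2$ satisfy $W_{jk}y_i=W_{ik}y_j+W_{ji}y_k$. Dividing by $v_j$ gives
\begin{equation}\label{eq:three}
B_{jk}\,y_i=\frac{v_i}{v_j}\,B_{ik}\,y_j+B_{ji}\,y_k,\qquad j<i<k.
\end{equation}
By linearity the same relation holds with $r$ in place of $y$.

Suppose that the constant $B_{m-1,m}$ is not zero, and define
\[
\Phi_m:=\frac{r_{m-1}r_m}{W_{m-1,m}}.
\]
Since $v_{m-1}$ divides $r_{m-1}$, the function $\Phi_m$ is holomorphic wherever $f$ is. Unless one of the two errors vanishes identically, we have $1/\Phi_m=1/e_m-1/e_{m-1}$. Hence $\Phi_m$ does not depend on the scalings, and
\begin{equation}\label{eq:phi}
\min\{|e_{m-1}|,|e_m|\}\le2|\Phi_m|.
\end{equation}
This is clear off a discrete set, and it extends by continuity to every point where $f$ is holomorphic. Note that $\Phi_0=e_0$.

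Finally, suppose that $f$ is holomorphic on $\{|z|\le R\}$ and that the nodes lie inside this disk. Since $\deg p_n<\deg v_n$, Cauchy's theorem gives Hermite's formula
\begin{equation}\label{eq:hermite}
r_n(z)=\frac{v_n(z)}{2\pi i}\int_{|\zeta|=R}\frac{q_n(\zeta)f(\zeta)}{v_n(\zeta)(\zeta-z)}\,d\zeta,\qquad|z|<R.
\end{equation}

\subsection{The Bisection Lemma}\label{sub:bis}

\begin{lem}\label{lem:bis}
Let all nodes lie in $\{|z|\le a\}$, let $n\ge1$, and let $y_{-1},y_n$ be scaled so that $\|B_{-1,n}\|=1$. Then there exist $m\in\{0,\dots,n\}$, scalings of $y_{m-1},y_m$ with $|B_{m-1,m}|=1$, and a polynomial $D$ with
\[
\deg D\le2n,\qquad M(D)\ge4^{-n},
\]
such that the following holds. For every $z\in\C$ and every linear form $L$ on $\C^2$,
\begin{equation}\label{eq:bis}
|D(z)|\max_{k\in\{m-1,m\}}|Ly_k(z)|\le2n\,s^{2n}(s+a)^{2n}\max_{k\in\{-1,n\}}|Ly_k(z)|,
\end{equation}
where $s=\max(1,|z|)$.
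\end{lem}

\begin{proof}
We construct nested pairs of indices $(j,k)$ with $\|B_{jk}\|=1$, starting from $(-1,n)$. Given such a pair, put $d=k-j-1$. If $d=0$, we stop and set $m=k$.

Otherwise let $i=j+\lceil d/2\rceil$, so that $j<i<k$. By \eqref{eq:three}, the polynomials $B_{ji}$ and $B_{ik}$ are not both zero. Scale $y_i$ so that
\[
\max\{\|B_{ji}\|,\|B_{ik}\|\}=1.
\]
The next pair $(j',k')$ is $(j,i)$ or $(i,k)$, chosen so that $\|B_{j'k'}\|=1$. In both cases $d':=k'-j'-1\le\lfloor d/2\rfloor$.

Put $\Lambda_{jk}=\max\{|Ly_j(z)|,|Ly_k(z)|\}$. By \eqref{eq:B} and \eqref{eq:basic}, each of $B_{jk},B_{ji},B_{ik}$ has modulus at most $s^d$ at $z$. The polynomial $v_i/v_j$ has modulus at most $(s+a)^{2\lceil d/2\rceil}$ there. Hence \eqref{eq:three} gives
\begin{equation}\label{eq:step}
|B_{jk}(z)|\,\Lambda_{j'k'}\le2s^d(s+a)^{2\lceil d/2\rceil}\Lambda_{jk}.
\end{equation}

Let $d_0=n,d_1,\dots,d_N=0$ be the successive values of $d$. Since $d_{l+1}\le\lfloor d_l/2\rfloor$, we have
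\[
2^N\le2n,\qquad\sum_{l<N}d_l\le2n,\qquad\sum_{l<N}\lceil d_l/2\rceil\le\sum_{l<N}(d_l-d_{l+1})=n.
\]
Let $D$ be the product of the polynomials $B_{jk}$ over the $N$ steps. Then $\deg D\le2n$, and $M(D)\ge\prod_{l<N}2^{-d_l}\ge4^{-n}$ by \eqref{eq:basic}. Applying \eqref{eq:step} $N$ times yields \eqref{eq:bis}.
\end{proof}

We shall use the lemma in the following way. Start with $\|q_n\|=1$ and a number $\varepsilon>0$. Multiply $y_n$ by $\varepsilon^{-1/2}$ and take $y_{-1}=(0,-\varepsilon^{1/2})$, so that $\|B_{-1,n}\|=1$. Apply \eqref{eq:bis} with the form $L(q,p)=f(z)q-p$. At any point where the original linearized error satisfies $|r_n(z)|\le\varepsilon$, we obtain
\begin{equation}\label{eq:rbound}
|D(z)r_k(z)|\le2n\,s^{2n}(s+a)^{2n}\varepsilon^{1/2},\qquad k=m-1,m.
\end{equation}
The form $L(q,p)=q$ gives
\begin{equation}\label{eq:qbound}
\|Dq_k\|\le2n(1+a)^{2n}\varepsilon^{-1/2},\qquad k=m-1,m.
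\end{equation}

\section{Proofs}\label{sec:proofs}

We first prove the results on pairs, which follow directly from Lemma \ref{lem:bis}. We then prove Theorem \ref{thm:measure}. We use freely that the approximants commute with dilations of the variable.

\subsection{Proofs of Theorem \ref{thm:pair}, Corollary \ref{cor:point}, and Theorem \ref{thm:polar}}

\begin{proof}[Proof of Theorem \ref{thm:pair}]
In the classical case put $t=5\rho$ and $a=0$. In the multipoint case put $t=12\rho$ and $a=1/12$. In both cases put $x=\rho/t$.

Replace $f(z)$ by $f(tz)$. Then $|f|\le1$ in $\{|z|<1/t\}$, the nodes lie in $\{|z|\le a\}$, and we must prove \eqref{eq:pair} for $|z|\le x$. Let $\|q_n\|=1$. Using \eqref{eq:basic} in \eqref{eq:hermite} and letting $R\to1/t$, we get
\[
\|r_n\|\le\varepsilon:=\frac{t^{-n}}{1-t}\Big(\frac{t(1+a)}{1-at}\Big)^{2n+1}.
\]

Apply Lemma \ref{lem:bis} with this $\varepsilon$. On the unit circle, $|W_{m-1,m}|=|v_{m-1}|\ge(1-a)^{2n}$. Therefore \eqref{eq:rbound} gives
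\[
\|D^2\Phi_m\|\le4n^2\varepsilon\,(1+a)^{4n}(1-a)^{-2n}.
\]
We have $\deg D^2\le4n$ and $M(D^2)\ge16^{-n}$. By \eqref{eq:div} and \eqref{eq:phi}, for $|z|\le x$,
\[
\min\{|e_{m-1}(z)|,|e_m(z)|\}\le\frac{8t(1+a)}{(1-t)(1-at)}\;n^2
\left(\frac{16\,t\,(1+a)^6}{(1-at)^2(1-a)^2(1-x)^4}\right)^n.
\]
The first fraction is less than $1$, because $t\le1/40$. The base of the $n$-th power equals $80(5/4)^4\rho<196\rho$ in the classical case. In the multipoint case it equals $192(13/11)^6\rho/(1-\rho)^2<526\rho$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:point}]
If $f$ is rational, then $\Pi_n=f$ for large $n$. Assume that it is not. Choose $R_0\in(\kappa\rho,1)$, and let $P$ be a polynomial whose zeros are the poles of $f$ in $\{|z|\le R_0\}$, with their multiplicities.

For $n\ge\deg P$ we have $\deg(Pp_n)<\deg v_n$. So \eqref{eq:hermite} holds with $Pr_n$ and $Pf$ in place of $r_n$ and $f$. Repeat the preceding proof for $f(R_0z)$, with the linear form $L(q,p)=(Pf)(z)q-P(z)p$ in \eqref{eq:bis}. The function $P^2\Phi_m$ is holomorphic, and we obtain indices $m=m(n)\le n$ with
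\[
|P^2\Phi_m|\le C_f\,n^2(\kappa\rho/R_0)^n\quad\text{on }\{|z|\le\rho\}.
\]
Since $f$ is not rational, no $\Phi_m$ vanishes identically. Hence $m(n)\to\infty$. Both assertions now follow from \eqref{eq:phi}; for the second, use $m\le n$ and let $R_0\to1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:polar}]
We use the theorem of Pommerenke \cite{Pom}. It states that for all $\epsilon,\delta,R>0$ and all large $n$, we have $|e_n|\le\epsilon^n$ on $\{|z|\le R\}$ outside a set of capacity less than $\delta$.

Normalize $\|q_n\|=1$, and let $\Delta\subset\C\setminus E$ be a closed disk. Fix a closed annulus concentric with $\Delta$ and surrounding it, whose outer disk still avoids $E$. A set of small enough capacity misses one of the concentric circles in this annulus \cite[Sec.~5.3]{Ran}. Apply the maximum principle to $r_n=q_ne_n$ inside that circle and use \eqref{eq:basic}. We find that $\max_\Delta|r_n|^{1/n}\to0$.

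By a diagonal choice there are numbers $\varepsilon_n>0$ with $\varepsilon_n^{1/n}\to0$ such that, on each compact subset of $\C\setminus E$, we have $|r_n|\le\varepsilon_n$ for all large $n$. Apply Lemma \ref{lem:bis} with $a=0$ and $\varepsilon=\varepsilon_n$. This determines $m(n)$.

Let $\Delta\subset\C\setminus E$ be a closed disk with $0\notin\partial\Delta$. Below, $K$ denotes constants that depend only on $\Delta$. By \eqref{eq:rbound}, we have $|D^2\Phi_m|\le K^n\varepsilon_n$ on $\partial\Delta$ for large $n$. Since $\|D\|\ge4^{-n}$, the last inequality in \eqref{eq:basic}, transferred to $\Delta$, gives $\max_\Delta|D|\ge K^{-n}$. The first inequality in \eqref{eq:basic} and \eqref{eq:div}, transferred to $\Delta$, then give $|\Phi_m|\le K^n\varepsilon_n$ on the concentric disk of half the radius.

By \eqref{eq:phi} this proves the first assertion. The second is trivial if $f$ is rational. Otherwise it follows from the first, because $m(n)\le n$ and $m(n)\to\infty$ as in the previous proof.
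\end{proof}

\subsection{Proof of Theorem \ref{thm:measure}}

Fix the constants
\[
A=60,\qquad H=10A^2,\qquad R=5A^2H^2,\qquad C=2R.
\]
We may assume that $f$ is not constant. Replace $f(z)$ by $f(z/C)$, so that $f$ is holomorphic in $\{|z|<2R\}$. Put $g_k:=r_k/z^{2k+1}$. This function is holomorphic, and $\|g_k\|=\|r_k\|$. Since $e_k=z^{2k+1}g_k/q_k$, the estimate \eqref{eq:measure} amounts to
\begin{equation}\label{eq:goal}
|g_k/q_k|\le1
\end{equation}
on a disk $\{|z|\le\rho'\}$, off the exceptional set. Here $\rho'=C\rho\le1/2$.

In this notation, \eqref{eq:B} and \eqref{eq:three} read as follows for $0\le j<k<l$:
\begin{align}
B_{jk}&=q_kg_j-z^{2(k-j)}q_jg_k,\label{eq:Bg}\\
B_{jl}\,g_k&=B_{kl}\,g_j+z^{2(l-k)}B_{jk}\,g_l.\label{eq:threeg}
\end{align}
Throughout the proof $n$ is a large integer.

\smallskip\noindent
\textbf{Step 1: a balanced pair.} We claim that there is $m=m(n)\in\{1,\dots,n\}$ such that, after scaling,
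\begin{equation}\label{eq:balanced}
B_{m-1,m}=1,\qquad\|g_j\|\le A^nR^{-n/2},\qquad\|q_j\|\le A^nR^{n/2},\qquad j=m-1,m.
\end{equation}

Consider for a moment the function $f(2z)$, and normalize its denominator by $\|q_n\|=1$. Formula \eqref{eq:hermite} on the circle of radius $R/2$ gives $\|r_n\|\le\varepsilon:=(3/R)^n$ for large $n$. By \eqref{eq:rbound}, \eqref{eq:qbound} and \eqref{eq:div}, the pair given by Lemma \ref{lem:bis} satisfies
\[
|r_j|\le2n\,16^n\varepsilon^{1/2},\qquad|q_j|\le2n\,16^n\varepsilon^{-1/2}\qquad\text{on }\{|z|\le1/2\}.
\]
If $m=0$ for infinitely many $n$, then $|e_0|=|\Phi_0|\le4n^2\,256^n\varepsilon\to0$ on this disk, and $f$ is constant. So $m\ge1$ for large $n$.

In the variable of $f$, these bounds hold on the closed unit disk, and $|B_{m-1,m}|=2^{1-2m}$. Multiply both vectors by a constant of modulus $2^{m-1/2}\le2^n$, chosen so that $B_{m-1,m}=1$. Since $32\sqrt3<A$, we obtain \eqref{eq:balanced}.

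\smallskip\noindent
\textbf{Step 2: an alternative.} For $k>m$, relation \eqref{eq:three} gives
\begin{equation}\label{eq:coord}
y_k=B_{m-1,k}\,y_m-z^2B_{mk}\,y_{m-1}.
\end{equation}
Scale $y_k$ so that
\begin{equation}\label{eq:norm}
\max\{\|B_{m-1,k}\|,\|B_{mk}\|\}=1.
\end{equation}
Then
\begin{equation}\label{eq:G}
\|g_k\|\le G:=2A^nR^{-n/2}\qquad\text{for all }k\ge m-1.
\end{equation}
Computing $W_{kl}$ from \eqref{eq:coord}, we also get
\begin{equation}\label{eq:plucker}
B_{m-1,k}B_{ml}-B_{mk}B_{m-1,l}=z^{2(k-m)}B_{kl},\qquad m<k<l.
\end{equation}

For integers $\nu\ge2$ put $k_\nu=k_\nu(n):=m+\lceil2^{-\nu}n\rceil$. If $\nu<\mu$, then $m<k_\mu<k_\nu\le2n$ for large $n$. Call the pair $\{\nu,\mu\}$ \emph{close at $n$} if
\[
\|B_{k_\mu k_\nu}\|\le H^{-2n},
\]
and \emph{distant at $n$} otherwise. By the diagonal process there is an infinite set $\mathcal N$ of values of $n$ along which each pair is either eventually close or eventually distant. By Ramsey's theorem for pairs, there is an infinite set $\mathcal I$ of values of $\nu$ whose pairs are all of the same kind.

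\smallskip\noindent
\textbf{Step 3: all pairs in $\mathcal I$ are distant.} Fix an integer $N\ge8$. Choose $N$ elements of $\mathcal I$, each so large that $(4N^2)^{2^{-\nu}}<2$. Take $n\in\mathcal N$ large and consider the corresponding $N$ indices $k_\nu$. Put
\[
\tau:=\frac{(2H^2)^{-n}}{2G},\qquad S_k:=\{|z|\le1:|q_k(z)|<\tau\}.
\]

Let $k<l$ be two of these indices. On $S_k\cap S_l$, by \eqref{eq:Bg} and \eqref{eq:G},
\[
|B_{kl}|<2G\tau=(2H^2)^{-n}<2^{-n}\|B_{kl}\|.
\]
The degree of $B_{kl}$ is at most $l-m$, and $(4N^2)^{l-m}\le2^n$ for large $n$. Lemma \ref{lem:min} with $\eta=N^{-2}$ shows that $S_k\cap S_l$ has area at most $\pi N^{-4}$.

Thus the $N$ sets $S_k$ are pairwise disjoint outside a set of area at most $\pi N^{-2}$. One of them therefore has area at most $\pi/N+\pi/N^2<2\pi/N$. Select the corresponding index $k$, and put
\[
E_k:=\{|z|\le1/2:|q_k(z)|<2^{-n}\tau\}.
\]
On $\{|z|\le1/2\}\setminus E_k$ we have
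\[
|g_k/q_k|\le2G^2(4H^2)^n=8(4/5)^n\le1,
\]
which is \eqref{eq:goal}.

Now let $N\to\infty$, taking $n$ each time so large that the selected indices increase. Fix $\alpha\in(0,1)$ and apply Lemma \ref{lem:content} with $d=2n$ and $\delta=\sqrt{2/N}$. For large $N$ its exponential factor exceeds $2^{-n}$. Hence $\HH^\alpha(E_k)\le5\delta^{\alpha/2}\to0$. The case $\alpha\ge1$ follows, because the disks in an efficient covering have radii less than $1$. This proves \eqref{eq:measure} with $\rho'=1/2$.

\smallskip\noindent
\textbf{Step 4: all pairs in $\mathcal I$ are close.} Let $\nu$ be the least element of $\mathcal I$, and put
\[
\theta:=2^{-\nu}\le1/4,\qquad t:=H^{-1/\theta}.
\]
Let $\mu\to\infty$ in $\mathcal I$, and for each $\mu$ choose $n\in\mathcal N$ large enough. We obtain a sequence of values of $n$, and indices $k=k_\mu(n)\to\infty$ and $l=k_\nu(n)$, such that
\begin{equation}\label{eq:close}
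k-m=o(n),\qquad l-m=\lceil\theta n\rceil,\qquad\|B_{kl}\|\le H^{-2n}.
\end{equation}
By \eqref{eq:norm} we can write $\{j,j'\}=\{m-1,m\}$ with $\|B_{jk}\|=1$.

We first show that
\begin{equation}\label{eq:lower}
\|B_{jl}\|\ge3^{-n}.
\end{equation}
This is clear if $\|B_{jl}\|=1$. Otherwise $\|B_{j'l}\|=1$ by \eqref{eq:norm}, and \eqref{eq:basic} gives
\[
\|B_{jk}B_{j'l}\|\ge M(B_{jk})M(B_{j'l})\ge2^{-(k-m)-(l-m)}\ge2^{-n}.
\]
Since $\|B_{j'k}\|\le1$, identity \eqref{eq:plucker} yields $\|B_{jl}\|\ge2^{-n}-H^{-2n}\ge3^{-n}$.

Next we show that $g_k$ is much smaller near the origin than \eqref{eq:G} requires. On the circle $|z|=t$, relations \eqref{eq:threeg}, \eqref{eq:G} and \eqref{eq:close} give
\[
|B_{jl}\,g_k|\le G\big(H^{-2n}+t^{2(l-k)}\big)=G\,H^{-2n+o(n)}.
\]
The polynomial $B_{jl}$ has degree at most $d=\lceil\theta n\rceil$. By \eqref{eq:basic} and \eqref{eq:lower}, the Mahler measure of $B_{jl}(tz)$ is at least $(t/2)^d3^{-n}$. Apply \eqref{eq:div} on the disk of radius $t$, and recall that $t^{-\theta}=H$ and $3\cdot4^{1/4}<5$. For large $n$ we get
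\[
|g_k(z)|\le G\,H^{-2n+o(n)}(4/t)^d\,3^n\le G\,(5/H)^n,\qquad|z|\le t/2.
\]
Together with \eqref{eq:balanced}, this gives
\[
|q_jg_k|\le2(5A^2/H)^n=2^{1-n}\qquad\text{on }\{|z|\le t/2\}.
\]

Finally, $\|B_{jk}\|=1$ and $\deg B_{jk}\le k-m=o(n)$. Apply Lemma \ref{lem:min} with $d=k-m$ and $\eta=4(2/3)^{n/d}\to0$. It shows that $|B_{jk}|\ge(2/3)^n$ on the unit disk outside a set $E_k$ whose capacity and $\alpha$-contents tend to zero. On $\{|z|\le t/2\}\setminus E_k$, identity \eqref{eq:Bg} now gives
\[
|q_kg_j|\ge(2/3)^n-2^{1-n}\ge2^{-n}.
\]
Hence
\[
|g_k/q_k|\le2^n|g_kg_j|\le2^nG^2=4(2A^2/R)^n\le1.
\]
This proves \eqref{eq:measure} with $\rho'=t/2$ and $\cp(E_k)\to0$.

\smallskip\noindent
\textbf{Step 5: pointwise convergence.} Thin out the sequence of indices so that its $i$-th term $k$ satisfies $\HH^\alpha(E_k)\le2^{-i}$ for $\alpha=1,1/2,\dots,1/i$. The set of points that lie in infinitely many $E_k$ then has zero $\alpha$-content for arbitrarily small $\alpha$. It therefore has Hausdorff dimension zero. The map $z\mapsto|z|$ does not increase content, so the same holds for the set of radii whose circles meet infinitely many $E_k$. Since $C\rho\le1/2$, the remaining assertions follow from \eqref{eq:measure}. \qed

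\section{Examples}\label{sec:ex}

All approximants in this section are classical.

The exponent $n$ in \eqref{eq:pair} cannot be improved. Let $f(z)=z^{n+1}$. For $k\le n$ the pair $q_k=z^k$, $p_k=0$ satisfies the definition. Thus $\Pi_0=\dots=\Pi_n=0$, and the left side of \eqref{eq:pair} equals $|z|^{n+1}$ for every $m$. In particular, no constant $\kappa<1$ is admissible.

The pair in Theorem \ref{thm:pair} cannot in general be found near the end of the range. For $0<|b|<1$ let
\[
f(z)=\frac{b^{2n}}{2n}\sum_{j=1}^{2n}\Big(\frac zb\Big)^j.
\]
Then $|f|\le1$ in the unit disk, and
\[
\Pi_1(z)=\dots=\Pi_n(z)=\frac{b^{2n}}{2n}\,\frac{z}{b-z}.
\]
However small $b$ is, $\Pi_0=0$ is the only one of these $n+1$ approximants that is finite at $b$. Its error there is $|b|^{2n}$, in agreement with \eqref{eq:pair}.

The last example shows why the indices in Theorem \ref{thm:measure} must be selected. For $0<|b|<1/2$ let
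\[
g(z)=\Big(\frac{|b|^2}{8}\cdot\frac{z}{b-z}\Big)^n,
\]
and let $f$ be the Taylor polynomial of $g$ of degree $2n$. It has at most $n+1$ non-zero coefficients, each of modulus at most $2^{-n}$. So $|f|\le1$ in the unit disk. On the other hand, $\Pi_n=g$, and $|g|\ge2^n$ on the disk $|z-b|\le|b|^3/32$. An approximant of high order can thus be very large on a disk that lies arbitrarily close to the origin and whose size does not depend on the order. Divergence in measure of the full sequence for a single function is established in \cite{Lub83,Rak}.

\begin{thebibliography}{99}\small

\bibitem{ABMS} A.~I. Aptekarev, V.~I. Buslaev, A.~Mart\'inez-Finkelshtein, and S.~P. Suetin, Pad\'e approximants, continued fractions, and orthogonal polynomials, \emph{Russian Math. Surveys} 66 (2011), 1049--1131.

\bibitem{AKV} A.~I. Aptekarev, V.~Kaliaguine, and W.~Van Assche, Criterion for the resolvent set of nonsymmetric tridiagonal operators, \emph{Proc. Amer. Math. Soc.} 123 (1995), 2423--2430.

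\bibitem{Bak} G.~A. Baker, Jr., Counter-examples to the Baker--Gammel--Wills conjecture and patchwork convergence, \emph{J. Comput. Appl. Math.} 179 (2005), 1--14.

\bibitem{BGW} G.~A. Baker, Jr., J.~L. Gammel, and J.~G. Wills, An investigation of the applicability of the Pad\'e approximant method, \emph{J. Math. Anal. Appl.} 2 (1961), 405--418.

\bibitem{BGM} G.~A. Baker, Jr. and P.~Graves-Morris, \emph{Pad\'e Approximants}, 2nd ed., Cambridge University Press, 1996.

\bibitem{BY} L.~Baratchart and M.~Yattselev, Convergent interpolation to Cauchy integrals over analytic arcs, \emph{Found. Comput. Math.} 9 (2009), 675--715; arXiv:0812.3919.

\bibitem{Beck} B.~Beckermann, On the convergence of bounded J-fractions on the resolvent set of the corresponding second order difference operator, \emph{J. Approx. Theory} 99 (1999), 369--408.

\bibitem{Bus} V.~I. Buslaev, On the Baker--Gammel--Wills conjecture in the theory of Pad\'e approximants, \emph{Sb. Math.} 193 (2002), 811--823.

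\bibitem{GR} A.~A. Gonchar and E.~A. Rakhmanov, Equilibrium distributions and degree of rational approximation of analytic functions, \emph{Math. USSR-Sb.} 62 (1989), 305--348.

\bibitem{Gro} M.~Gromov, Hyperbolic groups, in \emph{Essays in Group Theory}, Springer, 1987, 75--263.

\bibitem{Lub83} D.~S. Lubinsky, Divergence of complex rational approximations, \emph{Pacific J. Math.} 108 (1983), 141--153.

\bibitem{Lub95} D.~S. Lubinsky, Convergence of diagonal Pad\'e approximants for functions analytic near $0$, \emph{Trans. Amer. Math. Soc.} 347 (1995), 3149--3157.

\bibitem{Lub03} D.~S. Lubinsky, Rogers--Ramanujan and the Baker--Gammel--Wills (Pad\'e) conjecture, \emph{Ann. of Math.} 157 (2003), 847--889.

\bibitem{Lub14} D.~S. Lubinsky, Reflections on the Baker--Gammel--Wills (Pad\'e) conjecture, in \emph{Analytic Number Theory, Approximation Theory, and Special Functions}, Springer, 2014, 561--571.

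\bibitem{Mar} A.~A. Markov, Deux d\'emonstrations de la convergence de certaines fractions continues, \emph{Acta Math.} 19 (1895), 93--104.

\bibitem{Nut} J.~Nuttall, The convergence of Pad\'e approximants of meromorphic functions, \emph{J. Math. Anal. Appl.} 31 (1970), 147--153.

\bibitem{Pom} Ch.~Pommerenke, Pad\'e approximants and convergence in capacity, \emph{J. Math. Anal. Appl.} 41 (1973), 775--780.

\bibitem{Rak} E.~A. Rakhmanov, On the convergence of Pad\'e approximants in classes of holomorphic functions, \emph{Math. USSR-Sb.} 40 (1981), 149--155.

\bibitem{Ran} T.~Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge University Press, 1995.

\bibitem{St1} H.~Stahl, The convergence of Pad\'e approximants to functions with branch points, \emph{J. Approx. Theory} 91 (1997), 139--204.

\bibitem{St2} H.~Stahl, Conjectures around the Baker--Gammel--Wills conjecture, \emph{Constr. Approx.} 13 (1997), 287--292.

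\bibitem{Wal} H.~Wallin, The convergence of Pad\'e approximants and the size of the power series coefficients, \emph{Applicable Anal.} 4 (1974), 235--251.

\end{thebibliography}

\end{document}
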